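\documentclass[twoside,a4paper,11pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{\sc Remark}
\newtheorem*{notation}{\sc Notation}

\newcommand{\kk}{\Bbbk}
\newcommand{\EE}{\mathbb{E}_\infty}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Sch}{\mathrm{S}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
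\newcommand{\kill}{/\!\!/}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\colim}{colim}

\title{A finite generation theorem for regular $\EE$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a connected $\EE$-algebra over a field of positive characteristic has finitely generated homotopy as soon as its residue field is a perfect module. In particular, finite unipotent groups in homotopy coherent coalgebras have finitely generated cohomology. This extends the finite generation theorem of Dwyer and Wilkerson from spaces to $\EE$-algebras, and it applies to formal moduli problems with a finite loop group. The proof is an induction on the Balmer spectrum. It also gives a new proof for finite loop spaces, which does not use unstable modules.
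\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Formal moduli problems are classified by dg Lie algebras in characteristic zero \cite{Lurie,Pridham}, and by partition Lie algebras in positive characteristic \cite{BM}. B.~Le Grignou and V.~Roca i Lucio \cite{LGR} approach these theorems by treating arbitrary homotopy coherent coalgebras as formal affine stacks. Their argument rests on a finiteness property of Koszul duality: it takes Artinian algebras, which are finite dimensional, to Lie algebras with finitely many cells. This paper is about the opposite direction. If the Lie side is finite dimensional, is the algebra of functions finitely generated?

\medskip

In positive characteristic we take the Lie side to be the loop group of the stack, or its Hopf algebra of distributions $U$. The functions on the stack are the cochains of $U$. So the question asks whether a finite group, defined only up to coherent homotopy, has finitely generated cohomology. The answer is known for strict groups and for topological ones.

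\begin{theorem*}[\cite{Golod,Venkov,Evens,FS,DW}]
Let $\kk$ be a field of characteristic $p>0$. Let $G$ be a finite group, a finite group scheme over $\kk$, or a loop space with finite mod $p$ homology. Then $\mathrm{H}^*(BG;\kk)$ is a finitely generated algebra.
\end{theorem*}

Graded Hopf algebras are treated in \cite{Wilkerson,Drupieski}, and group schemes over a Noetherian base in \cite{vdK}. W.~Dwyer, J.~Greenlees and S.~Iyengar \cite{DGI,Greenlees} give the finiteness of $G$ an intrinsic meaning: the cochain algebra $R$ is \textit{regular}, in the sense that $\kk\otimes_R\kk$ is finite dimensional. The existing proofs do not apply to a general regular $\EE$-algebra, for the following reasons.

\medskip

\textbf{The algebraic method.} E.~Friedlander and A.~Suslin embed the group in $\mathrm{GL}_n$ and restrict universal classes. C.~Wilkerson uses a central series. Neither is available for a homotopy coherent group. One can compare $U$ with the strict Hopf algebra $\pi_*U$, which gives a spectral sequence with a Noetherian page, but one must then show that it degenerates. In a strictly commutative dg algebra the $p$-th power of an even element $x$ is a cycle. In an $\EE$-algebra its boundary is a Dyer--Lashof operation applied to $dx$, and need not vanish.

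\medskip

\textbf{The topological method.} W.~Dwyer and C.~Wilkerson use Lannes' theory of unstable modules to build maximal tori, and conclude by a transfer argument. This requires the Steenrod operation $P^0$ to be the identity. That already fails for infinitesimal group schemes, where $P^0$ is nilpotent, and a connective algebra has no such structure at all.

\medskip

\textbf{General results.} We call an augmented $\EE$-algebra $R$ \textit{connected} if $\pi_0R=\kk$ and $R$ is either connective or coconnective.

\begin{theoremintro}[Theorem \ref{thm:main}]\label{thm:A}
Let $\kk$ be a field of characteristic $p>0$ and let $R$ be a connected $\EE$-algebra over $\kk$. If $\kk\otimes_R\kk$ is finite dimensional, then $\pi_*R$ is a finitely generated $\kk$-algebra.
\end{theoremintro}

No instability, formality or strictness is assumed. In terms of groups, the result reads as follows.

\begin{theoremintro}[Theorem \ref{thm:groups}]\label{thm:B}
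Let $U$ be a group object in $\EE$-coalgebras over $\kk$, with finite dimensional homotopy. Suppose that $U$ is connective and $\pi_0U$ is local, or that its augmentation ideal lies in degrees $\leq-2$. Then $\mathrm{Ext}_U(\kk,\kk)$ is finitely generated, and $\mathrm{Ext}_U(M,\kk)$ is a finite module over it for every finite dimensional $M$.
\end{theoremintro}

Theorem \ref{thm:B} gives one proof for finite groups, finite loop spaces, unipotent finite group schemes and connected graded Hopf algebras. To our knowledge it is new for finite higher group schemes and for loop groups of spectral formal moduli problems. It has two limits. It does not recover the non-unipotent case of \cite{FS}. It also leaves open the case where $\pi_0R\neq\kk$, or where $R$ has homotopy on both sides of degree zero.

\medskip

\textbf{Explaining the method.} We have to produce elements of $\pi_*R$. We first produce them on closed subsets of the Balmer spectrum of $R$, as central self-maps of perfect modules, which we call \textit{functions}. We then extend them, one hypersurface at a time. There are three steps.

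\begin{enumerate}
\item Functions defined on iterated zero loci separate the points of the spectrum (Theorem \ref{thm:separation}). This step does not use regularity.

\smallskip

\item By regularity, $R$ is a perfect $R\otimes R$-module. Combined with the first step, this shows that finitely many functions cut out the diagonal of a suitable closed set $Y$, away from a hypersurface $t=0$.

\smallskip

\item Suppose that finite generation holds on this hypersurface. Then the second step forces the $t$-power torsion to be bounded (Proposition \ref{prop:torsion}), so functions extend from the hypersurface to $Y$. This is the heart of the proof. It works by blowing up until the functions on the hypersurface satisfy linear equations.
\end{enumerate}

Several tools come from earlier work. The calculus of self-maps is that of M.~Hopkins and J.~Smith \cite{HS}. Balanced endomorphisms, and the plan of iterating zero loci, are due to B.~Sanders \cite{Sanders}. A counterpart of the first step for schemes is in \cite{IO}, and rational $\EE$-rings are studied in \cite{Mathew}. Our Schur functors are those of Smith's construction \cite[Appendix C]{Ravenel}. Lemma \ref{lem:amalgam} is a form of Balmer's ``nerves of steel'' property, which is deduced from Schur-finiteness in \cite{Hyslop,ISF}; we include the short proof needed here. Bounded torsion is also the key to \cite{vdK}, where it is obtained from universal classes. Admissible blow-ups are M.~Raynaud's \cite{Raynaud}.

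\subsection*{Conventions}
The field $\kk$ has characteristic $p>0$, and is algebraically closed until Theorem \ref{thm:main}. Gradings are homological. An \textit{algebra} is an $\EE$-algebra over $\kk$, and all tensor products and $\Hom$ objects are derived. Elements, ideals, primes and fraction fields are homogeneous. When $p=2$, every degree counts as even. Polynomial rings on even generators are viewed as algebras with zero differential. We omit the shifts in the notation for graded maps. The letter $q$ denotes a sufficiently large power of $p$, which may grow from one occurrence to the next.

\medskip

We write $\Spc(R)$ for the Balmer spectrum of perfect $R$-modules, and use the following facts \cite{Balmer,BF}.

\begin{enumerate}
\item The closed constructible subsets of $\Spc(R)$ are the supports of perfect modules. They separate points. A perfect module $Y$ lies in the thick subcategory generated by $X$ if and only if $\supp Y\subseteq\supp X$.

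\item If a constructible set contains the intersection of a family of constructible sets, it contains a finite subintersection. We call this \textit{compactness}.

\item A quasi-compact open set $\mathcal U$ is the spectrum of a localization $R_{\mathcal U}$. The fiber of $R\to R_{\mathcal U}$ is a filtered colimit of perfect modules supported outside $\mathcal U$. Let $R_x$ be the colimit of the $R_{\mathcal U}$ for $x\in\mathcal U$. A perfect module $M$ has $M\otimes R_x\neq0$ if and only if $x\in\supp M$.

\item A map $R\to T$ induces $\Spc(T)\to\Spc(R)$. We write $Z_T$ for the preimage of a subset $Z$. We have $(\supp M)_T=\supp(M\otimes_RT)$.
\end{enumerate}

\section{Functions on the Balmer spectrum}

In this section we attach a ring of functions to each closed constructible set. We fix an algebra $R$, and modules are perfect unless they are described as telescopes or localizations.

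\subsection{Scalar endomorphisms}

\begin{definition}[Scalar endomorphism]
Let $f\in\pi_*\End(X)$ and $g\in\pi_*\End(Y)$ have the same even degree. We write $f\approx g$ if $f\otimes1-1\otimes g$ is nilpotent on $X\otimes Y$. We say that $f$ is \textit{scalar} if $f\approx f$. An endomorphism of any degree is \textit{balanced} if $f\otimes1=1\otimes f$.
\end{definition}

If $f$ is scalar, then $f^q$ is balanced. For $p$ odd, a balanced endomorphism of odd degree is nilpotent, by the sign rule.

\begin{notation}
We write $X_f$ for the cone of $\lambda-f$ on $X[\lambda]$. This perfect $R[\lambda]$-module is $X$, with $\lambda$ acting by $f$.
\end{notation}

\begin{lemma}\label{lem:HS}
Let $f,g,h$ be even endomorphisms of $X,Y,W$.
\begin{enumerate}
\item The relation $f\approx g$ depends on $(X,f)$ only through $\supp X_f$. If it holds, then $g^q\alpha=\alpha f^q$ for all $\alpha\in\pi_*\Hom(X,Y)$.
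\item If $f\approx g\approx h$ and $\supp X\cap\supp W\subseteq\supp Y$, then $f\approx h$.
\item If $f$ is scalar and $\supp Y\subseteq\supp X$, then $Y$ has a scalar endomorphism $g'$ with $g'\approx f^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $f\approx g$ if and only if the tensor product over $R[\lambda]$ of $X_f$ with the telescope $Y[\lambda][(\lambda-g)^{-1}]$ vanishes. This depends only on $\supp X_f$. The dual of $X_f$ is a shift of $(X^\vee)_{f^\vee}$ and has the same support. Hence $f^\vee\approx g$, which says that $\alpha\mapsto g\alpha-\alpha f$ is nilpotent. Its $q$-th power is $\alpha\mapsto g^q\alpha-\alpha f^q$.

\medskip

(2) The map $f-h$ is nilpotent on $X\otimes Y\otimes W$. So its telescope on $X\otimes W$ is killed by $Y$, hence by $(X\otimes W)^\vee$. The canonical map from $X\otimes W$ to this telescope is therefore zero.

\medskip

(3) Any such $g'$ is scalar by (2). We check that the modules supported in $\supp X$ which admit one form a thick subcategory. By (1) and (2), high $p$-powers of these endomorphisms commute with any given map. So they restrict to retracts and extend to cones. An extension $g'$ to a cone satisfies $g'\approx f^q$, because an endomorphism of a triangle which is nilpotent on two terms is nilpotent on the third.
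\end{proof}

\begin{definition}[Function]
Let $Z$ be closed and constructible. A \textit{function} on $Z$ is a class, for the relation $\approx$, of scalar endomorphisms of modules with support $Z$. Functions form a reduced graded commutative ring $\OO(Z)$, with sum $f\otimes1+1\otimes g$ and product $f\otimes g$. We put $\V(f)=\supp\cone(f)$ and $\D(f)=Z\setminus\V(f)$, and say that $f$ \textit{vanishes} at the points of $\V(f)$.
\end{definition}

Tensoring restricts functions to smaller closed sets and pulls them back along maps of algebras. Even elements of $\pi_*R$ are functions on $\Spc(R)$. The telescope of $f$ kills $\cone(f)$, so $f$ restricts to zero on $\V(f)$. It follows that $f=0$ if and only if $\V(f)=Z$. It also follows that the functions vanishing at a point $x$ form a prime ideal, which we call the \textit{prime of $x$}.

\medskip

We use Lemma \ref{lem:HS} constantly, in the following form. Given finitely many functions on $Z$, their $q$-th powers act on any module $M$ supported in $Z$. After increasing $q$, these actions satisfy any finite list of relations which hold in $\OO(Z)$. They also commute with any finite list of maps between such modules. We write $M/f$ for the cone of such an action of a power of $f$, and $M[f^{-1}]$ for its telescope.

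\begin{lemma}\label{lem:loc}
Let $X$ have support $Z$, let $s\in\OO(Z)$, and let $\mathcal U$ be the complement of $\V(s)$.
\begin{enumerate}
\item Let $\varphi$ be a function on $\D(s)\subseteq\Spc(R_{\mathcal U})$, for instance the restriction of a function on a closed set containing $\D(s)$. Then some $s^N\varphi^q$ extends to $Z$.
\item If $\D(s)$ lies in a closed constructible set $Z'$, then a power of $s$ on $X$ factors through a module supported in $Z\cap Z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The telescope $X[s^{-1}]$ kills the modules supported in $\V(s)$, and the fiber of $X\to X[s^{-1}]$ is a colimit of such modules. Hence $X[s^{-1}]\simeq X\otimes R_{\mathcal U}$. So $\varphi^q$ is represented by a balanced endomorphism $f/s^n$ with $f\in\pi_*\End(X)$. A power of $s$ kills $f\otimes1-1\otimes f$, so some $s^mf$ is balanced. This proves (1).

\medskip

For (2), let $\mathcal U'$ be the complement of $Z'$. The function $s$ is nilpotent on $X\otimes R_{\mathcal U'}$. So a power of $s$ on $X$ lifts to the fiber of $X\to X\otimes R_{\mathcal U'}$. It factors through a finite stage of that filtered colimit.
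\end{proof}

\begin{notation}
We write $Q(X)$ for the fiber of the difference of the two maps $\End(X)\to\End(X\otimes X)$. It is supported in $\supp X$ and has a canonical element $1$. The image of $\pi_*Q(X)$ in $\pi_*\End(X)$ is the set of balanced endomorphisms.
\end{notation}

\subsection{Admissible sets}

\begin{definition}[Admissible set]
The \textit{admissible} sets are the smallest family of subsets of $\Spc(R)$ which contains $\Spc(R)$, and contains $\V(f)$ whenever $f$ is a function on one of its members. A \textit{stratum} is a set $\D(s)$, where $s$ is a function on an admissible set. Two points are \textit{equivalent}, written $x\sim y$, if they lie in the same admissible sets.
\end{definition}

Admissible sets and strata are stable under finite intersections and preimages. So maps of algebras preserve equivalence. The class $[x]$ is the intersection of the strata containing $x$. The ring $\colim\OO(Z)$, taken over the admissible sets $Z\ni x$, is a domain, since a function which vanishes at $x$ becomes zero in it. We write $\kappa(x)$ for its fraction field, which depends only on $[x]$.

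\medskip

A function on an admissible set containing a class vanishes on all of the class or nowhere on it. Conversely, suppose that a subset $\Sigma$ has this property for all functions on admissible sets containing it. By induction, each admissible set then contains $\Sigma$ or misses it, so $\Sigma$ lies in one class.

\begin{lemma}\label{lem:generic}
Let $\FF$ be a family of admissible sets stable under finite intersections, and let $\pp$ be a minimal prime of $A=\colim_{Y\in\FF}\OO(Y)$. The intersection $\Sigma$ of the strata $\D(s)$, for $s\in\OO(Y)$ with $Y\in\FF$ and $s\notin\pp$, is a class. It consists of the points of $\bigcap\FF$ with prime $\pp$. For $x\in\Sigma$, the field $\kappa(x)$ is purely inseparable over the fraction field of $A/\pp$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is non-empty by compactness. The prime of each of its points lies in $\pp$, hence equals $\pp$. Let $\varphi$ be a function on an admissible set containing $\Sigma$. This set contains one of the $\D(s)$. By Lemma \ref{lem:loc}, some $s^N\varphi^q$ agrees on $\D(s)$ with an element of $A$. So $\varphi$ vanishes everywhere or nowhere on $\Sigma$, and $\varphi^q$ lies in the fraction field of $A/\pp$. Finally $\Sigma$ is a whole class, since it is an intersection of strata.
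\end{proof}

\section{Schur functors}

The goal of this section is to measure the size of a perfect module at a point, in a way that supports can detect.

\subsection{The size of a module}
For a finitely generated projective $\kk[\Sy_n]$-module $P$, we put $\Sch_P(M)=(P\otimes M^{\otimes n})_{h\Sy_n}$. This is a natural retract of a finite sum of copies of $M^{\otimes n}$. Let $\Res P$ be the restriction of $P$ to $\Sy_{n-1}$. The module $\Sch_P(M\oplus N)$ splits according to the degree in $N$. The term of degree zero is $\Sch_P(M)$, and the term of degree one is $\Sch_{\Res P}(M)\otimes N$.

\begin{lemma}\label{lem:schur}
Let $M'\to M\to M''$ be a cofiber sequence. Then $\Sch_P(M)$ has a finite filtration with associated graded $\Sch_P(M'\oplus M'')$. If the sequence splits after tensoring with a module $W$, not necessarily perfect, then
\[
\Sch_P(M)\otimes W^{\otimes n}\simeq\Sch_P(M'\oplus M'')\otimes W^{\otimes n}~.
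\]
\end{lemma}

\begin{proof}
Apply $\Sch_P$ to the filtered module $M'\to M$. The result is a retract of a finite sum of copies of the $n$-th tensor power of this filtered module. After tensoring with $W^{\otimes n}$, that tensor power is split. So the connecting maps of the retract become zero.
\end{proof}

\begin{definition}[Size]
The \textit{size} $\nu_x(M)$ of a perfect module at $x$ is the least $n\geq1$ such that $x\notin\supp\Sch_P(M)$ for some non-zero projective $\kk[\Sy_n]$-module $P$.
\end{definition}

\begin{lemma}\label{lem:size}
The size is finite, and $\nu_x(M\oplus R[j])>\nu_x(M)$ for all $j$.
\end{lemma}

\begin{proof}
The inequality follows from the term of degree one above, since $\Res P$ is non-zero and projective.

\medskip

For finiteness, $M$ is a retract of a finite cell module. By Lemma \ref{lem:schur}, it suffices to treat a graded vector space $H$ of dimension $d$. The partition with rows $(p-1)m,(p-1)(m-1),\dots,p-1$ has no hook length divisible by $p$. So its Specht module over $\mathbb Z_p$ is projective \cite{JK}. Let $P$ be its reduction to $\kk$. Then $\Sch_P(H)$ has the same dimension as the corresponding Schur functor in characteristic zero. That functor vanishes once the partition contains a square of side $d+1$ \cite{BR}, which holds for $m>2d$.
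\end{proof}

\subsection{Two consequences}

\begin{lemma}\label{lem:amalgam}
Let $T$ and $T'$ be $R$-algebras. If $z\in\Spc(T)$ and $z'\in\Spc(T')$ lie over the same point $x$, then $\Spc(T\otimes_RT')$ has a point over $z$ and $z'$.
\end{lemma}

\begin{proof}
Suppose not. By compactness there are perfect modules $X$ and $X'$, with supports containing $z$ and $z'$, such that the rings $W=\End_T(X)\otimes_TT_z$ and $W'=\End_{T'}(X')\otimes_{T'}T'_{z'}$ satisfy $W\otimes_RW'=0$. The ring $W$ is a retract of each $W^{\otimes n}$. So a perfect $R$-module $M$ has $M\otimes W^{\otimes n}\neq0$ if and only if $x\in\supp M$. The same holds for $W'$.

\medskip

Let $I$ be the fiber of $R\to W$. The unit of $W'$ lifts to $I\otimes W'$, hence to $N\otimes W'$ for some perfect module $N$ mapping to $I$. The composite $\xi:N\to R$ becomes zero after tensoring with $W$, and split surjective after tensoring with $W'$. Let $L$ be its fiber. Then $R[-1]\to L\to N$ splits after tensoring with $W$, and $L\to N\to R$ splits after tensoring with $W'$. Lemmas \ref{lem:schur} and \ref{lem:size} give
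\[
\nu_x(L)=\nu_x(N\oplus R[-1])>\nu_x(N)=\nu_x(L\oplus R)>\nu_x(L)~,
\]
which is absurd.
\end{proof}

\begin{lemma}\label{lem:uniform}
Every admissible set $Z$ is the support of a module $X$ with the following property. There is a finite dimensional graded vector space $H$ such that, for all $P$, all $R$-algebras $T$ and all perfect $T$-modules $M$ and $M'$, the supports of
\[
\Sch_P\big((X\otimes M)\oplus M'\big)\quad\text{and}\quad\Sch_P\big((H\otimes M)\oplus M'\big)
\]
meet $Z_T$ in the same set.
\end{lemma}

\begin{proof}
For $Z=\Spc(R)$ take $X=R$. Suppose that $X$ and $H$ work for $Z$, and let $f\in\OO(Z)$. Choose $W$ with support $\V(f)$. For $q$ large, $f^q$ acts on $X$ and $f^q\otimes W=0$. The cofiber sequence $X\to X/f^q\to X[j]$ therefore splits after tensoring with $W$. By Lemma \ref{lem:schur}, the module $X/f^q$ and the vector space $H\oplus H[j]$ work for $\V(f)$.
\end{proof}

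\section{Separation of points}

We show in this section that equivalent points are equal. The idea is to lift equivalent points along cell attachments, until a given module has been killed.

\subsection{Tensor products}
Let $x\in\Spc(R)$ and $x'\in\Spc(R')$. We write $\boxtimes$ for the external tensor product of modules. We write $Z\times Z'$ for the set of points of $\Spc(R\otimes_\kk R')$ which lie over $Z$ and $Z'$. Elements of $\OO(Z)\otimes\OO(Z')$ are functions on it. So each point $w$ of $[x]\times[x']$ determines a prime $\qq_w$ of $\kappa(x)\otimes_\kk\kappa(x')$.

\begin{proposition}\label{prop:kunneth}
Every prime $\qq$ of $\kappa(x)\otimes_\kk\kappa(x')$ is $\qq_w$ for some point $w$ over $x$ and $x'$. The points of $[x]\times[x']$ with prime $\qq$ are all equivalent.
\end{proposition}

\begin{proof}
Consider admissible sets $Z\ni x$ and $Z'\ni x'$, with finitely generated subalgebras $D\subseteq\OO(Z)$ and $D'\subseteq\OO(Z')$ which inject into $\kappa(x)$ and $\kappa(x')$. Any finite set of functions lies in such subalgebras once $Z$ and $Z'$ are small enough. Let $L$ and $L'$ be their fraction fields. Since $\kk$ is perfect, $L\otimes L'$ is a localization of a smooth algebra. So the maximal ideal of $(L\otimes L')_\qq$ is generated by a regular sequence $b_1,\dots,b_r$ in $\qq\cap(D\otimes D')$. The set $\Sigma$ of points of $[x]\times[x']$ with prime $\qq$ is the filtered intersection, over all these choices, of the sets $\V(b)\cap\D(s)$ with $s\in D\otimes D'$ and $s\notin\qq$.

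\medskip

For perfect modules $E$ and $E'$ supported in $Z$ and $Z'$, let $(E\boxtimes E')/b$ be the iterated cone of powers $b_i^{q_i}$. The ring $(D\otimes D')^q$ acts on all the modules involved. The module $\pi_*E\otimes\pi_*E'$ becomes free over $(L\otimes L')^q$ after localization, so the $b_i^{q_i}$ form a regular sequence on it at $\qq$. Therefore
\begin{equation}\label{eq:regular}
\pi_*\big((E\boxtimes E')/b\big)_\qq\cong(\pi_*E\otimes\pi_*E')_\qq\big/(b_1^{q_1},\dots,b_r^{q_r})~.
\end{equation}
The same formula holds after tensoring $E$ with $R_x$ and $E'$ with $R'_{x'}$.

\medskip

Suppose that $x\in\supp E$ and $x'\in\supp E'$. The non-zero elements of $D^q$ act invertibly on $E\otimes R_x\neq0$, and likewise for $E'$. So the localized version of \eqref{eq:regular} is non-zero. Hence each $\V(b)\cap\D(s)$ has a point over $\supp E\cap\mathcal U$ and $\supp E'\cap\mathcal U'$, for all quasi-compact open neighbourhoods $\mathcal U$ of $x$ and $\mathcal U'$ of $x'$. Compactness gives the first assertion.

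\medskip

Now let $\varphi$ be a function on an admissible set containing $\Sigma$. We must show that it vanishes everywhere or nowhere on $\Sigma$. By compactness and Lemma \ref{lem:loc}, we may assume that $\varphi$ is a function on some $\V(b)$. Choose $X$ and $X'$ with supports $Z$ and $Z'$. Form the cones $K=(X\boxtimes X')/b$ and $K'=(Q(X)\boxtimes Q(X'))/b$ simultaneously, one $b_i$ at a time. We obtain a map
\[
K'\longrightarrow\Hom(X\boxtimes X',K)
\]
which sends $1$ to the projection $\pr$. By \eqref{eq:regular}, for some $s\notin\qq$ the element $s\varphi^q\cdot1$ of $\pi_*K'$ lifts to $\pi_*Q(X)\otimes\pi_*Q(X')$. Hence
\[
s\varphi^q\circ\pr=\pr\circ h~,
\]
where $h$ is a sum of external products of balanced endomorphisms. As a function, $h$ lies in $\OO(Z)\otimes\OO(Z')$.

\medskip

It follows that a $p$-power $\theta$ of the function $s\varphi^q-h$ kills $\pr$. By \eqref{eq:regular}, the element $\pr$ generates $\pi_*\Hom(X\boxtimes X',K)_\qq$ as a right module over $\pi_*\End(X\boxtimes X')_\qq$. So $\theta$ kills this whole module. But $\Hom(X\boxtimes X',K)$ has support $\V(b)$, and the elements outside $\qq$ are invertible at each point of $\Sigma$. So $\theta$ vanishes on $\Sigma$. Thus $\varphi$ vanishes at a point of $\Sigma$ if and only if $h\in\qq$.
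\end{proof}

\subsection{Free algebras}
Let $F$ be the free algebra on one homogeneous generator. It is graded by weight, with $\kk$ in weight zero. The ring $\pi_*F$ is free graded commutative, and polynomial if $p=2$. Its generators are the admissible Dyer--Lashof monomials of large enough excess \cite[Chapter IX, Theorem 2.1]{BMMS}. When $p$ is odd and $w$ is a generator of odd degree $2s-1$, the class $\beta Q^sw$ is again a generator. We call the image of $\Spc(\kk)$ in $\Spc(F)$ the \textit{origin}.

\begin{lemma}\label{lem:free}
The origin is the only point of $\Spc(F)$ at which all even classes of positive weight vanish.
\end{lemma}

\begin{proof}
We first decompose $F$ as an associative algebra. Suppose that $p$ is odd, and let $w$ be a generator of degree $2s-1$. Let $C_w$ be the cobar construction of the Hopf algebra $\kk[\xi]/(\xi^p)$, where $\xi$ is primitive of degree $2s$ and weight one. Its homotopy is exterior on $w$ and polynomial on the $p$-fold Massey power $y$ of $w$. As an associative algebra, $C_w$ has one cell in each of the weights $1,\dots,p-1$.

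\medskip

The free $\EE$-algebra on $w$ is acyclic in weights $2,\dots,p-1$. So it receives an associative map from $C_w$ which preserves $w$ and the weight. It also maps back to $C_w$, because $C_w$ is an $\EE$-algebra. The composite fixes $w$, hence $y$. So $y$ maps to a non-zero multiple of $\beta Q^sw$, which spans the homotopy in that weight and degree (compare \cite{Kochman}). For each remaining polynomial generator $z$, put $C_z=\kk[z]$. Multiplication in $F$ now gives an equivalence of augmented associative algebras $\bigotimes_iC_i\simeq F$.

\medskip

Let $x$ be a point as in the statement and let $M$ be a perfect $F$-module. Then $M$ is extended from a perfect module $M_0$ over a finite tensor product $C$ of the $C_i$. The $C$-module $\kk$ is perfect; let $K$ be its extension to $F$. Killing the polynomial generators of $\pi_*C$ gives a $C$-module built from finitely many shifts of $\kk$. Its extension to $F$ is the tensor product of the cones of these generators, whose support contains $x$. So $x\in\supp K$.

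\medskip

Suppose that $M\otimes_F\kk=M_0\otimes_C\kk$ is non-zero. Since $C$ is an augmented $\EE$-algebra, $\kk$ then lies in the thick subcategory generated by $M_0$. So $x\in\supp K\subseteq\supp M$. Suppose instead that it is zero. Then $\Hom_F(M,K)=0$, because $K$ is a sum of shifts of $\kk$ as a $C$-module. So $x\notin\supp M$. Thus $x$ and the origin lie in the same supports.
\end{proof}

\subsection{Attaching a cell}
Let $o\in\pi_*R$ be classified by a map $F\to R$, and put $T=R\kill o=R\otimes_F\kk$. The Hopf algebra $F'=\kk\otimes_F\kk$ is again free on one generator. We have $T\otimes_RT\simeq T\otimes F'$, and the second inclusion $\psi:T\to T\otimes F'$ is a coaction.

\medskip

We fix a class $\Sigma\subseteq\Spc(R)$ such that $\Sigma_T$ is non-empty. Some point of $\Sigma$ maps to the origin of $\Spc(F)$, so all of them do, by Lemma \ref{lem:free}. By Lemma \ref{lem:amalgam}, the map $\Sigma_T\to\Sigma$ is surjective.

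\begin{lemma}\label{lem:descent}
Let $Z\supseteq\Sigma$ be admissible. Let $g\in\OO(Z_T)$ be a function whose two pullbacks to $T\otimes_RT$ agree. Then $g$ vanishes everywhere or nowhere on $\Sigma_T$.
\end{lemma}

\begin{proof}
We descend $g$ to a stratum around $\Sigma$ by constructing a module supported on its graph. Take $X$ and $H$ as in Lemma \ref{lem:uniform}. After passing to a power, $g$ is an element of $\pi_*(\End(X)\otimes T)$ whose two pullbacks are equal.

\medskip

Write $\kk$ as a filtered colimit of perfect $F$-modules under $F$. Extending a large enough stage to $R$, we obtain a perfect module $e:R\to N$ and a lift $\gamma:X\to X\otimes N$ of $g$. We can arrange that $\gamma$ becomes $e\circ g$ over $T$. Since $F\to T$ factors through $\kk$, we have $N\otimes T\simeq T\oplus(H'\otimes T)$ for a graded vector space $H'$, with $e$ the first inclusion. Let $C$ be the cone of $\gamma-\lambda e$ over $R[\lambda]$. Then
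\[
C\otimes T\simeq(X\otimes T)_g\oplus\big(X\otimes H'\otimes T[\lambda]\big)~.
\]
Choose a non-zero projective $P$, with $n$ minimal, such that $\Sch_P(H\otimes H')=0$, and put $Y=\Sch_P(C)$. We expand $Y\otimes T$ using Lemma \ref{lem:uniform}. The term of degree zero in $(X\otimes T)_g$ vanishes. The term of degree one is a non-zero sum of shifts of $(X\otimes T)_g$, by minimality of $n$. Hence
\begin{equation}\label{eq:graph}
\supp(Y\otimes T)=\supp(X\otimes T)_g\quad\text{in }\Spc(T[\lambda])~.
\end{equation}

Lemma \ref{lem:uniform} also shows that $Y_\infty=\Sch_P(X\otimes\cone(e))$ vanishes over $T$. So its support misses $\Sigma$, and hence misses a stratum $\D(s)\supseteq\Sigma$, with $s$ a function on an admissible set $Z'\subseteq Z$. We \textit{restrict to this stratum}: we localize $R$ away from $\V(s)$ and tensor all modules with a module of support $Z'$. Now $Y_\infty=0$.

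\medskip

We claim that $Y$ is now perfect over $R$. Give $\lambda$ and a new variable $\mu$ weight one, and form $Y$ from $\mu\gamma-\lambda e$ instead. We get a perfect weight graded $R[\lambda,\mu]$-module. Its weight pieces are perfect over $R$, and their colimit along $\mu$ is $Y$. The cone of $\mu$ is perfect over $R[\lambda]$. So in large weights it agrees with its localization at $\lambda$, which is $Y_\infty[\lambda^{\pm1}]=0$. The colimit therefore stabilizes, which proves the claim.

\medskip

Let $f$ be the action of $\lambda$ on the perfect $R$-module $Y$. By \eqref{eq:graph} and Lemma \ref{lem:HS}, we have $f\approx g$ over $T$, and $\supp Y$ contains $\Sigma$. So $h=f\otimes1-1\otimes f$ is nilpotent over $T$. Equivalently, for a polynomial variable $\tau$, the cone of $1-\tau h$ vanishes over $T[\tau]$. By Lemma \ref{lem:amalgam}, its support in $\Spc(R[\tau])$ has no point over $\Sigma$. After restricting to a smaller stratum contained in $\supp Y$, this cone is zero, so $h$ is nilpotent. Thus $f$ is a function on a stratum containing $\Sigma$, and it pulls back to $g$. By Lemma \ref{lem:loc} it vanishes everywhere or nowhere on $\Sigma$.
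\end{proof}

\begin{proposition}\label{prop:cell}
Let $x\sim y$ in $\Spc(R)$, and let $\tilde y\in\Spc(R\kill o)$ lie over $y$. Then there is a point $\tilde x\sim\tilde y$ over $x$.
\end{proposition}

\begin{proof}
Let $\Sigma=[x]$, and let $A=\colim\OO(Z_T)$ over the admissible sets $Z\supseteq\Sigma$. Let $I\subseteq A$ be the ideal of functions which vanish on $\Sigma_T$.

\medskip

\textit{Step 1. A function which vanishes on the fiber over one point $z\in\Sigma$ lies in $I$.} We represent a power of it by a balanced element $g$ of $\pi_*(\End(X)\otimes T)$. This vector space is a comodule over $\pi_*F'$. It is therefore a comodule over the quotient by the nilradical, which is a connected weight graded polynomial Hopf algebra. Write $\psi(g)=\sum g_\alpha\otimes m_\alpha$ in the basis of monomials of this quotient. The $g_\alpha$ are even and balanced. They span a finite dimensional subcomodule containing $g$.

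\medskip

The function $\psi(g)$ vanishes at all points over $z$. By compactness, there is a point $\zeta\in\Spc(F')$ at which no non-zero polynomial vanishes. For any point $v\in\Spc(T)$ over $z$, the ring $\kappa(v)\otimes\kappa(\zeta)$ is a domain. Applying Proposition \ref{prop:kunneth} to its zero ideal, we see that each $g_\alpha$ vanishes at $v$.

\medskip

Since the Hopf algebra is connected, the subcomodule has a basis $g_1,\dots,g_m$ such that $\psi(g_i)-g_i\otimes1$ involves only the $g_j$ with $j<i$. Suppose that $g\notin I$, and let $g_i$ be the first basis element outside $I$. The two pullbacks of $g_i$ agree over $\Sigma$, hence over a stratum $\D(s)\supseteq\Sigma$. So Lemma \ref{lem:descent} applies to $sg_i$. But $g_i$ vanishes over $z$ and not on all of $\Sigma_T$, which is a contradiction.

\medskip

\textit{Step 2. There are equivalent points $x'$ and $y'$ over $x$ and $y$.} Let $\pp$ be a minimal prime of $A$ contained in the prime of $\tilde y$. By compactness, each element of $I$ is killed by a function from $R$ which does not vanish on $\Sigma$. So $I\subseteq\pp$. By Step 1, no element outside $\pp$ vanishes on a whole fiber. By compactness, the class which Lemma \ref{lem:generic} attaches to $\pp$ meets every fiber over $\Sigma$.

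\medskip

\textit{Step 3.} By Lemma \ref{lem:amalgam}, there is a point $y''$ of $\Spc(T\otimes_RT)$ over $y'$ and $\tilde y$. Since $T\otimes_RT\simeq T\otimes F'$, Proposition \ref{prop:kunneth} gives a point $x''\sim y''$ over $x'$. We take $\tilde x$ to be its image under the second projection.
\end{proof}

\begin{theorem}\label{thm:separation}
For every algebra $R$, equivalent points of $\Spc(R)$ are equal.
\end{theorem}

\begin{proof}
Let $x\sim y$, and let $M$ be perfect with $y\notin\supp M$. It suffices to show that $x\notin\supp M$. Replacing $M$ by $M\oplus M[1]$, we may assume that it is a finite cell module. Let $T$ be the universal $R$-algebra with a nullhomotopy of the evaluation map $M^\vee\otimes M\to R$. Then $M\otimes T=0$. We also have $T\otimes R_y\simeq R_y$, so $\Spc(T)$ has a point over $y$.

\medskip

A cell filtration of $M^\vee\otimes M$ exhibits $T$ as the result of finitely many operations $(-)\kill o$. Applying Proposition \ref{prop:cell} to each in turn, we find a point of $\Spc(T)$ over $x$. Hence $x\notin\supp M$.
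\end{proof}

\section{Regular algebras}

For the rest of the proof, $R$ is a connected algebra such that $\kk\otimes_R\kk$ is finite dimensional. We call a module \textit{bounded} if it is bounded below in the connective case, and bounded above in the coconnective case. Perfect modules are bounded.

\subsection{First definitions}

\begin{lemma}\label{lem:nakayama}
A bounded module $N$ with $N\otimes_R\kk=0$ is zero. The $R$-module $\kk$ is perfect, and so is the $R\otimes R$-module $\Delta=R$.
\end{lemma}

\begin{proof}
Let $S$ be any connected algebra and let $N$ be a non-zero bounded $S$-module. The bar construction shows that the extreme non-zero homotopy group of $N$ injects into $\pi_*(N\otimes_S\kk)$. This gives the first assertion. Killing one of these classes by a free cell lowers the dimension of $N\otimes_S\kk$. So $N$ is perfect whenever that dimension is finite. Apply this to $\kk$ over $R$, and to $\Delta$ over $R\otimes R$. In both cases the tensor product is $\kk\otimes_R\kk$.
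\end{proof}

Let $m\in\Spc(R)$ be the image of $\Spc(\kk)$. For a non-zero perfect module $M$, the module $M\otimes_R\kk$ is a non-zero sum of shifts of $\kk$. So $\supp\kk$ lies in every non-empty support, and $\supp\kk=\{m\}$.

\medskip

Since $\End(X)$ is bounded, all non-zero functions of non-zero degree have degrees of the same sign. A function $f$ of degree zero on a non-empty set is constant. Indeed, it has a single eigenvalue $c$ on $X\otimes_R\kk$, so the bounded module $X[(f-c)^{-1}]$ vanishes by Lemma \ref{lem:nakayama}.

\begin{definition}[Finite set]
An admissible set $Y$ is \textit{of finite type} if there are functions $f_1,\dots,f_d$ on $Y$ with the following property. For every perfect module $M$ supported in $Y$, the homotopy $\pi_*M$ is finitely generated over $\kk[f_1^q,\dots,f_d^q]$.
\end{definition}

Admissible subsets of a set of finite type are of finite type. An admissible set contained in $\{m\}$ is of finite type, since the modules supported there are built from $\kk$. Our goal is to prove that $\Spc(R)$ is of finite type.

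\subsection{Bounded torsion}

\begin{lemma}\label{lem:valuation}
Let $\mathcal V$ be a valuation ring, let $t\in\mathcal V$ be non-zero, and let $n=N+3$. Let $H$ be a $\mathcal V/t^n$-module. Suppose that $x,x'\in H$ satisfy $t^N(x'\otimes x-x\otimes x')=0$ in the ordinary tensor product $H\otimes_{\mathcal V}H$. Then
\[
t^{n-1}(\alpha x'-\beta x)=0
\]
for some $\alpha,\beta\in\mathcal V$, one of which is $1$.
\end{lemma}

\begin{proof}
We may assume that $H$ is finitely presented. It is then a direct sum of modules $\mathcal V/c_i$ with $c_i\mid t^n$. The summands with $c_i\mid t^{n-1}$ are killed by $t^{n-1}$, so we discard them. Let $u_i,v_i\in\mathcal V$ lift the remaining coordinates of $x$ and $x'$. Then $t^N(v_iu_j-u_iv_j)\in t^{n-1}\mathcal V$ for all $i$ and $j$.

\medskip

If all the coordinates lie in $t\mathcal V$, any $\alpha$ and $\beta$ will do. Otherwise, write some $(u_j,v_j)$ as $\delta(\alpha,\beta)$, where $\delta\mid t$ and one of $\alpha,\beta$ is $1$. Then $\alpha v_i-\beta u_i\in t^{n-2-N}\mathcal V=t\mathcal V$ for all $i$.
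\end{proof}

\begin{proposition}\label{prop:torsion}
Let $Y$ be admissible, and let $t=a_1,a_2,\dots,a_r$ be functions on $Y$, with $t$ of non-zero degree. Suppose that $\V(t)$ is of finite type and that
\begin{equation}\label{eq:diagonal}
(Y\times Y)\cap\D(t\otimes1)\cap\bigcap_i\V(a_i\otimes1-1\otimes a_i)\subseteq\supp\Delta~.
\end{equation}
Then for every perfect module $M$ supported in $Y$, the $t$-power torsion of $\pi_*M$ is killed by a single power of $t$.
\end{proposition}

\begin{proof}
We may replace the $a_i$ by $p$-powers, and assume that their degrees are divisible by $2$. Apply the construction $X\mapsto X_f$ to each $a_i$ in turn. This makes $M$ a perfect module over $R\otimes B$, where $B=\kk[\lambda_1,\dots,\lambda_r]$, supported where $\lambda_i=a_i$. We write $t$ for $\lambda_1$, and put $M/t^n=M\otimes_BB/t^n$.

\medskip

Let $f_1,\dots,f_d$ exhibit $\V(t)$ as a set of finite type. For each $n$, we represent the $f_j^q$ by commuting $R\otimes B$-linear endomorphisms $\varphi_j$ of $M/t^n$. Then $\pi_*(M/t^n)$ is finitely generated over $\kk[\varphi]=\kk[\varphi_1,\dots,\varphi_d]$. We will need no compatibility between different values of $n$.

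\medskip

\textit{Step 1. The two copies of $\varphi_j$ agree up to a fixed power of $t$.} The module $M\otimes_BM$ is perfect over $R\otimes R\otimes B$. By \eqref{eq:diagonal}, the part of its support where $t\neq0$ lies over $\supp\Delta$. By Lemma \ref{lem:loc}, some $t^N$ factors through a perfect module supported over $(Y\times Y)\cap\supp\Delta$. Put $n=N+3$. On $M/t^n\otimes_BM/t^n$, the map $t^N$ then factors through a perfect module supported over $(\V(t)\times\V(t))\cap\supp\Delta$.

\medskip

The function $f_j\otimes1-1\otimes f_j$ is zero on this set. Indeed $\Delta\otimes(X\boxtimes X)\simeq X\otimes_RX$, and $f_j$ is scalar. Put $\mathcal A=\End_{R\otimes B}(M/t^n)$. Increasing $q$, we obtain from Lemma \ref{lem:HS} that
\begin{equation}\label{eq:relation}
t^N(\varphi_j\otimes1-1\otimes\varphi_j)=0\quad\text{in }\pi_*(\mathcal A\otimes_B\mathcal A)~.
\end{equation}

\textit{Step 2. Bockstein spectral sequences.} From now on we use only the $B$-module structures. We tensor everything with $\kk[u^{\pm1}]$, where $|u|=2$, and rescale $t$ and the $\varphi_j$ to degree zero. We keep the name $B$ for the degree zero part of $B[u^{\pm1}]$, which is an ordinary polynomial ring. We write $\mathrm H=\pi_0\oplus\pi_1$.

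\medskip

For a finitely generated $B$-algebra $B'$, put $M_{B'}=M\otimes_BB'$. Its $t$-Bockstein spectral sequence has $B'$-linear differentials $d_i$, and pages
\[
E_i(M_{B'})\cong t^{i-1}\,\mathrm H(M_{B'}/t^i)~.
\]
Each page is finitely generated over $B'[\varphi]$, for the $\varphi_j$ attached to $M/t^i$. This follows from the Tor spectral sequence, since $B$ has finite global dimension. The differentials need not commute with the $\varphi_j$. The next step removes this difficulty.

\medskip

\textit{Step 3. The spectral sequence degenerates on a blow-up.} Consider the blow-ups of $\Spec B$ along ideals which contain a power of $t$. The inverse limit of their closed subsets $t=0$ is quasi-compact, and maps onto each of these subsets. Let $v$ be a point of the limit, and let $\OO_v$ be the colimit of the local rings at its images. In $\OO_v$, every finitely generated ideal containing a power of $t$ is principal.

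\medskip

It follows that $\mathcal V=\OO_v/\bigcap_it^i\OO_v$ is a valuation ring. Indeed, if $a\notin t^i\OO_v$, then $(a,b,t^i)$ is generated by $a$ or by $b$, so divisibility is a total order. Taking $b=0$ shows that $a$ divides $t^i$, so $\mathcal V$ is a domain. Since $\mathcal A$ is a $B/t^n$-module, we have $\mathcal A\otimes_B\OO_v\simeq\mathcal A\otimes_B\mathcal V$.

\medskip

Over a valuation ring the K\"unneth map is injective. So \eqref{eq:relation} allows us to apply Lemma \ref{lem:valuation} to $H=\pi_0(\mathcal A\otimes_B\mathcal V)$, with $x=1$ and $x'=\varphi_j$. We get relations
\[
t^{n-1}(\alpha_j\varphi_j-\beta_j)=0~,\qquad\text{with }\alpha_j=1\text{ or }\beta_j=1~.
\]
They already hold in $\pi_0(\mathcal A\otimes_BB')$, for an affine neighbourhood $\Spec B'$ of the image of $v$ in some blow-up. They persist under further base change. By quasi-compactness, there is one ideal $J$, containing a power of $t$, such that opens of this kind cover the locus $t=0$ in the blow-up of $J$.

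\medskip

On such an open, $E_n(M_{B'})$ is a finitely generated module over $B'[\varphi]/(\alpha_j\varphi_j-\beta_j)$. This ring is a localization of $B'$, so the later differentials are linear over it. The ascending chain of boundaries therefore stabilizes. Away from $t=0$ all pages vanish. Hence there is an $i_0$ such that $d_i=0$ for $i\geq i_0$ on every affine open of the blow-up.

\medskip

\textit{Step 4. Descent from the blow-up.} Let $\mathcal B=\bigoplus_lJ^l$ be the Rees algebra, and let $\mathcal B_+$ be its irrelevant ideal. For $g\in J=\mathcal B_1$, the ring $\mathcal B[g^{-1}]$ is a Laurent polynomial ring over a chart of the blow-up. So for $i\geq i_0$, the differential $d_i$ of $M_{\mathcal B}$ takes values in the $\mathcal B_+$-power torsion.

\medskip

The $\mathcal B_+$-power torsion of $E_{i_0}(M_{\mathcal B})$ is finitely generated over $\mathcal B[\varphi]$, and the $\varphi_j$ preserve the Rees degree. So it vanishes in Rees degrees $\geq l$, for some $l$. By induction on $i\geq i_0$, in these degrees we have $E_i=E_{i_0}$ and $d_i=0$. Thus the Bockstein spectral sequence of $M'=M\otimes_BJ^l$ degenerates at $E_{i_0}$.

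\medskip

This means that each $t$-power torsion element of $\mathrm H(M')$ is the sum of an element killed by $t^{i_0}$ and a multiple of $t$. Hence $t^{i_0}$ times the torsion submodule is $t$-divisible. Choose $c$ with $t^c\in J^l$. Then $t^c$ on $M$ factors through $M'$. So for every torsion element $x\in\pi_*M$, the element $t^{c+i_0}x$ is infinitely divisible by $t$. In the original grading $t$ has non-zero degree and $M$ is bounded. Therefore $t^{c+i_0}x=0$.
\end{proof}

\begin{corollary}\label{cor:finite}
Under the hypotheses of Proposition \ref{prop:torsion}, the set $Y$ is of finite type.
\end{corollary}

\begin{proof}
We first show that each function $f$ on $\V(t)$ has a $p$-power which extends to $Y$. Let $X$ have support $Y$, and put $Q=Q(X)$. Replacing $t$ by a power, we may assume that it acts compatibly on $X$ and $Q$. Let $t^c$ kill the $t$-power torsion of $\pi_*Q$. We have maps
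\[
Q/t^{c+1}\longrightarrow Q/t\longrightarrow\Hom(X,X/t)~,
\]
which send $1$ to the projection $\pr$. Consider the image in $\pi_*(Q/t)$ of the element $f^q\cdot1$ of $\pi_*(Q/t^{c+1})$. Its boundary is $t^c$ times a torsion element, so it lifts to $\pi_*Q$. We obtain a balanced endomorphism $\tilde f$ of $X$ with $\pr\circ\tilde f=f^q\circ\pr$.

\medskip

So a $p$-power of the function $\tilde f-f^q$ on $\V(t)$ kills $\pr$. Suppose that this function is non-zero at $x\in\V(t)$. Then $\pr\otimes R_x=0$, so $t$ has a right inverse on $X\otimes R_x$. A power of $t$ is central, so $t$ is invertible there, which contradicts $x\in\V(t)$. Hence $\tilde f$ extends $f^q$.

\medskip

Extend in this way powers of the functions $f_1,\dots,f_d$ which exhibit $\V(t)$ as a set of finite type. Let $M$ be supported in $Y$. The quotient of $\pi_*M$ by a power of $t$ embeds in $\pi_*(M/t)$, so it is finitely generated over $\kk[\tilde f_1^q,\dots,\tilde f_d^q]$. Since $M$ is bounded, the graded Nakayama lemma shows that $\pi_*M$ is finitely generated over $\kk[t^q,\tilde f_1^q,\dots,\tilde f_d^q]$.
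\end{proof}

\subsection{Finite generation}

\begin{theorem}\label{thm:main}
Let $\kk$ be any field of characteristic $p>0$, and let $R$ be a connected $\EE$-algebra over $\kk$ such that $\kk\otimes_R\kk$ is finite dimensional. Then $\pi_*R$ is a finitely generated $\kk$-algebra.
\end{theorem}

\begin{proof}
The hypotheses and the conclusion are unaffected by field extensions, so we assume that $\kk$ is algebraically closed. It suffices to show that $\Spc(R)$ is of finite type. Suppose that it is not. By Zorn's lemma there is a maximal family $\FF$ of admissible sets which contains $\Spc(R)$, is stable under finite intersections, and has no member of finite type. Put $Z=\bigcap\FF$ and $A=\colim_{Y\in\FF}\OO(Y)$. The ring $A$ is reduced, and $m\in Z$. If $t\in A$ is non-zero, then $\V(t)\notin\FF$. By maximality, $\V(t)\cap Y$ is then of finite type for some $Y\in\FF$.

\medskip

Suppose first that $A=\kk$. By Lemma \ref{lem:generic} and Theorem \ref{thm:separation}, the set $Z$ is the single point $m$. Since $\{m\}$ is constructible, it belongs to $\FF$ by compactness. But it is of finite type, a contradiction.

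\medskip

So $A$ has a non-zero element $t_0$ of non-zero degree. Choose a minimal prime $\pp$ which does not contain it. By Lemma \ref{lem:generic} and Theorem \ref{thm:separation}, exactly one point $x\in Z$ has prime $\pp$. Consider a point $w\in Z\times Z$ such that

\begin{enumerate}
\item $s\otimes1$ does not vanish at $w$, for all $s\in A\setminus\pp$;
\item $a\otimes1-1\otimes a$ vanishes at $w$, for all $a\in A$.
\end{enumerate}

Both projections of $w$ equal $x$. Since $\kappa(x)$ is purely inseparable over the fraction field of $A/\pp$, the prime $\qq_w$ is the kernel of the multiplication $\kappa(x)\otimes\kappa(x)\to\kappa(x)$. The image of $x$ under the diagonal map $\Spc(R)\to\Spc(R\otimes R)$ has the same prime. By Proposition \ref{prop:kunneth} and Theorem \ref{thm:separation}, it equals $w$. Hence $w\in\supp\Delta$.

\medskip

The set $\supp\Delta$ is constructible by Lemma \ref{lem:nakayama}. By compactness, \eqref{eq:diagonal} therefore holds for some $Y\in\FF$, some $t\notin\pp$ and finitely many $a_i$. We multiply $t$ by $t_0$ and add it to the $a_i$. We then shrink $Y$ within $\FF$ so that $\V(t)$ is of finite type. Corollary \ref{cor:finite} shows that $Y$ is of finite type, a contradiction.
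\end{proof}

\section{Examples}

In this section $\kk$ is any field of characteristic $p>0$.

\subsection{Finite groups in coalgebras}
Let $U$ be a group object in $\EE$-coalgebras, that is, a homotopy coherent cocommutative Hopf algebra. Its bar construction is an $\EE$-coalgebra. The dual of the bar construction is the cochain algebra $C^*(U)=\Hom_U(\kk,\kk)$.

\begin{theorem}\label{thm:groups}
Suppose that $\pi_*U$ is finite dimensional and that one of the following holds.
\begin{enumerate}
\item The algebra $U$ is connective and $\pi_0U$ is local.
\item The augmentation ideal of $U$ lies in degrees $\leq-2$.
\end{enumerate}
Then $\pi_*C^*(U)$ is finitely generated. For every $U$-module $M$ with finite dimensional homotopy, $\pi_*\Hom_U(M,\kk)$ is a finitely generated module over it.
\end{theorem}

\begin{proof}
The bar construction shows that $R=C^*(U)$ is connected. It is coconnective in the first case and connective in the second.

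\medskip

Every module $M$ as in the statement is built from finitely many shifts of $\kk$. In the first case this follows from its Postnikov tower and from composition series. In the second case, all operations on a minimal $\mathcal A_\infty$-model of $M$ by elements of the augmentation ideal lower the degree, so we can filter by degree. Hence $\Hom_U(M,\kk)$ is a perfect $R$-module. Taking $M=U$ shows that $\kk$ is perfect over $R$, so Theorem \ref{thm:main} applies. Perfect modules over $R$ then have finitely generated homotopy, since $\pi_*R$ is Noetherian.
\end{proof}

\subsection{Formal moduli problems}
Let $X$ be a formal moduli problem over Artinian $\EE$-algebras, as in \cite{BM,LGR}. Its algebra of functions $\OO_X$ is the limit of the Artinian algebras $A$ over all maps $\Spec A\to X$.

\begin{corollary}
Suppose that the loop group $\Omega X$ is represented by an Artinian algebra $A$ with $\pi_0A=\kk$ and $\pi_1A=0$. Then $\pi_*\OO_X$ is a finitely generated $\kk$-algebra.
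\end{corollary}

\begin{proof}
The tangent complex is conservative and preserves sifted colimits \cite{BM}. So $X$ is the geometric realization of the bar construction of $\Omega X$. The augmentation ideal of $\OO_X$ is computed by maps from $X$ to the formal moduli problems $A'\mapsto\Omega^\infty\Sigma^n\mathfrak m_{A'}$. So $X\mapsto\OO_X$ takes colimits to limits, and $\OO_X\simeq C^*(A^\vee)$. The second case of Theorem \ref{thm:groups} applies.
\end{proof}

\subsection{Finite loop spaces}

\begin{corollary}[Dwyer--Wilkerson \cite{DW}]
Let $X$ be a connected space such that $\mathrm H_*(\Omega X;\mathbb F_p)$ is finite. Then $\mathrm H^*(X;\mathbb F_p)$ is finitely generated.
\end{corollary}

\begin{proof}
The group $\pi_1X$ is finite. If it is a $p$-group, apply the first case of Theorem \ref{thm:groups} to $U=C_*(\Omega X;\mathbb F_p)$. In general, let $X'$ be the cover which corresponds to a Sylow $p$-subgroup. The transfer makes $\mathrm H^*(X)$ a direct summand of the Noetherian ring $\mathrm H^*(X')$, as an $\mathrm H^*(X)$-module. So $\mathrm H^*(X)$ is Noetherian, and hence finitely generated.
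\end{proof}

\subsection{Higher group schemes}
When $U$ is discrete, the first case of Theorem \ref{thm:groups} is the unipotent case of \cite{FS}. When $U$ is a connected graded Hopf algebra with zero differential, it is the theorem of \cite{Wilkerson}. The chains on any simplicial cocommutative Hopf algebra also form a group object in $\EE$-coalgebras. So we obtain the following statement, in which the individual terms $U_n$ may be infinite dimensional.

\begin{corollary}
Let $U_\bullet$ be a simplicial cocommutative Hopf algebra over $\kk$, such that $\pi_*U_\bullet$ is finite dimensional and $\pi_0U_\bullet$ is local. Then $\mathrm{Ext}_{U_\bullet}(\kk,\kk)$ is finitely generated.
\end{corollary}

This applies to the group algebras of simplicial groups, which gives back $p$-compact groups. It applies equally to the restricted enveloping algebras of simplicial restricted Lie algebras, which are their infinitesimal counterparts, and to any simplicial Hopf algebra which mixes the two.

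\begin{remark}
Connectedness is used in two essential places. It makes $R$ perfect over the uncompleted tensor product $R\otimes R$, and it rules out infinitely $t$-divisible classes. For an arbitrary formal moduli problem with a finite loop group, one would have to work with a completed tensor product. We do not know whether Proposition \ref{prop:kunneth} holds for it.
\end{remark}

\end{document}
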